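\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\def\fg{{\mathfrak g}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{sit}[thm]{Situation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The moduli of covers with a simple branch point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider indecomposable covers of the projective line which have one
simple branch point and otherwise arbitrary ramification. We prove that
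every component of every Hurwitz space of such covers maps to the moduli
space of curves with maximal rank. In genus $g\geq 2$ a component thus
dominates $\cM_g$ exactly when there are at least $3g$ branch points. This
answers a question of Zariski for these covers, and the pointed version
answers a question of Liu and Osserman. On each component the Tschirnhausen
bundle is generically balanced, and the monodromy is Zariski dense in the
symplectic group. The main tool is a vanishing theorem for isomonodromic
deformations in arbitrary rank. We also show that these Hurwitz spaces can
have arbitrarily many components, even in genus $0$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines how many moduli a curve acquires when we move the
branch points of a map from it to $\PP^1$. A cover of genus $g\geq 2$ with
$r$ branch points depends on $r-3$ parameters, so the answer is at most
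$\min\{r-3,3g-3\}$. We show that equality holds as soon as the cover is
indecomposable and one of its branch points is simple. There is no
restriction on the degree, on the genus, or on the other branch points, and
the result applies to each component of the Hurwitz space separately.

The problem goes back to Zariski \cite{za}, who used the inequality
$r\geq 3g$ to show that a general curve of genus greater than $6$ has no
solvable map to $\PP^1$. The same inequality is the starting point for the
classification of the monodromy groups of maps from a general curve
\cite{g-m,g-s}. Zariski's question, as recorded in \cite[\S 5]{l-o}, asks
for the converse: does a Hurwitz space with at least $3g$ branch points
dominate $\cM_g$? Some hypothesis is needed, since composing a hyperelliptic
map with rational functions produces as many branch points as we like.
Positive answers have been obtained for particular types of ramification.
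For simply branched covers the number of moduli is classical; see
\cite{a-c}. Magaard and V\"olklein \cite{m-v} treat $3$-cycles and double
transpositions, and further covers with even monodromy are constructed in
\cite{a-p}. Liu and Osserman ask a pointed version of the question for
pure-cycle covers with $3g$ simple branch points \cite[Question 5.4]{l-o},
and their irreducibility theorem in higher genus is conditional on it.

For general ramification, one difficulty is that the components of the
Hurwitz space have not been classified. A degeneration can exhibit one
component with the expected number of moduli, but says nothing about the
others. Our argument does not need to know what the components are.

Here are the precise statements; the terminology is explained in \S 2.

\begin{thm}\label{main}
Let $f:X\to\PP^1$ be an indecomposable cover of genus $g$, and let
$A\subset X$ consist of $m$ points, with $2g-2+m>0$. Let $B$ be the union of
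$f(A)$ and the branch locus, and put $r=\#B$. Suppose that $f$ has a simple
branch point none of whose unramified preimages lies in $A$. Then the image
of the forgetful map
$$\pi:\cH(f,A)\to\cM_{g,m}$$
has dimension $\min\{r-3,\,3g-3+m\}$. Here $\cH(f,A)$ is the component of
the Hurwitz space which contains $(f,A)$.
\end{thm}

\begin{cor}\label{zariski}
Let $f$ be an indecomposable cover of degree $d$ and genus $g\geq 2$, with
$r$ branch points. Suppose either that $f$ has a simple branch point, or
that $d\leq 2g$. Then $\cH(f)$ dominates $\cM_g$ if and only if $r\geq 3g$.
\end{cor}

Theorem \ref{main} also answers the question of Liu and Osserman; see
Corollary \ref{lo}. In genus $0$, the map on Teichm\"uller spaces induced by
$\pi$ is the Thurston pullback map. This map can be constant for
decomposable covers \cite{bekp}, and Filom \cite{fi} gives lower bounds for
its rank in terms of the ramification. Under our hypotheses, Theorem
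\ref{main} gives the generic rank exactly.

A single simple branch point makes the cover general in two further
respects. Both hold however small $r$ is in comparison with $g$.

\begin{thm}\label{second}
Let $f:X\to\PP^1$ be an indecomposable cover of genus $g$ with a simple
branch point $t$. Consider the one-parameter family obtained by moving $t$
and fixing the other branch points.
\begin{itemize}
\item[(i)] For a general member, the bundle $f_*\cO_X/\cO_{\PP^1}$ is
balanced.
\item[(ii)] If $g\geq 1$, the monodromy of the family on $H^1(X,\ZZ)$ is
Zariski dense in $\Sp_{2g}$, and the Jacobian of a very general member has
endomorphism ring $\ZZ$.
\end{itemize}
\end{thm}

For a general simply branched cover, balancedness is a theorem of Ballico
\cite{ba}; see also \cite{clv}.

To prove Theorem \ref{main}, we identify the kernel and cokernel of $d\pi$
with $H^0$ and $H^1$ of a vector bundle on $\PP^1$, which deforms
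isomonodromically as the simple branch point moves. Theorem \ref{vanish}
below says that, for an irreducible connection with a moving pole whose
residue has rank one and non-integral trace, one of these two groups
generically vanishes. The bundle underlying a general isomonodromic
deformation has been studied by Bolibrukh \cite{bo}, Heu \cite{he}, and
Biswas, Heu and Hurtubise \cite{bhh}. Landesman and Litt \cite{l-l} show
that it need not be semistable. They also prove that it is semistable when
the rank is small compared with the genus of the base, and that on $\PP^1$
the distinct degrees of its summands are consecutive integers. We need these
degrees to take at most two values. To obtain this we pair a section at one
time with a Serre dual section at another time, a device modeled on the
bilinear identity of soliton theory \cite{djkm}.

One might hope instead to prove that the Hurwitz spaces in question are
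irreducible. Irreducibility is known for pure-cycle covers of genus $0$
\cite{l-o}, and for covers with monodromy $S_d$ and at least $3(d-1)$ simple
branch points \cite{ku}. Wajnryb \cite{wa} treats covers with two non-simple
branch points. Our last result shows that irreducibility can fail badly
under the hypotheses of Theorem \ref{main}.

\begin{thm}\label{many}
There is a constant $c>0$ with the following property. For infinitely many
$d$, the Hurwitz space of genus-$0$ covers of degree $d$ with three simple
branch points and three further branch points, of types
$$(2^{d/2}),\qquad (3^{d/3}),\qquad (6^{d/6-1},1^6),$$
has at least $cd^3$ components whose covers have monodromy group $S_d$.
\end{thm}

We do not settle Zariski's question for indecomposable covers of degree
greater than $2g$ without a simple branch point. Remark \ref{spin} shows
that our vanishing theorem does not extend to that setting.

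\section{Notation and terminology}

We work over $\CC$. A {\bf cover} is a map $f:X\to\PP^1$ of degree
$d\geq 2$ from a smooth connected projective curve, and its {\bf genus} is
that of $X$. It is {\bf indecomposable} if there is no field strictly
between $\CC(\PP^1)$ and $\CC(X)$. A branch point is {\bf simple} if it has
$d-1$ preimages. By Jordan's theorem, a primitive subgroup of $S_d$
containing a transposition is $S_d$. Thus a cover with a simple branch point
is indecomposable if and only if its monodromy group is $S_d$.

A {\bf marked cover} $(f,A)$ is a cover together with a finite, possibly
empty, set $A\subset X$. We always write $B$ for the union of $f(A)$ and the
branch locus, and we order both $A$ and $B$. Suppose that $r=\#B\geq 3$,
which is automatic if $2g-2+\#A>0$. As the points of $B$ move, the cover and
the subset $A\subset f^{-1}(B)$ move with them. The marked covers obtained
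in this way, up to isomorphisms of source and target, form a component
$\cH(f,A)$ of a {\bf Hurwitz space}. It is finite \'etale over $\cM_{0,r}$,
and so is smooth and irreducible of dimension $r-3$. We write $\cH(f)$ if
$A$ is empty. When there are automorphisms, moduli spaces are to be read as
stacks.

The tangent spaces to $\cH(f,A)$ and $\cM_{g,m}$ are
$H^1(\PP^1,T_{\PP^1}(-B))$ and $H^1(X,T_X(-A))$. A local vector field on
$\PP^1$ which vanishes on $B$ lifts to one on $X$ which vanishes on
$f^{-1}(B)$. Regluing $\PP^1$ by a cocycle of such fields reglues $X$ by the
lifted cocycle. Hence $d\pi$ is the map on $H^1$ induced by the inclusion
\begin{equation}\label{lift}
T_{\PP^1}(-B)\hookrightarrow f_*\bigl(T_X(-A)\bigr).
\end{equation}

A bundle $\bigoplus_i\cO(n_i)$ on $\PP^1$ is {\bf balanced} if
$|n_i-n_j|\leq 1$ for all $i,j$. The dual of $f_*\cO_X/\cO_{\PP^1}$ is the
{\bf Tschirnhausen bundle} of $f$.

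We use the following notation whenever a point $t$ of a curve $Y$ is to be
moved. We take a local coordinate $w$ centered at $t$, defined for
$|w|\leq 1$, and set
$$\Delta=\{|w|<1\},\qquad U=Y\smallsetminus\{|w|\leq 1/2\},\qquad
D=\{\tau\in\CC:|\tau|<1/2\}.$$
The symbol $\oint$ denotes integration over $|w|=3/4$. For $\tau\in D$ and
$|w|>1/2$, the power $(1-\tau/w)^\alpha$ is given by the binomial series.

\begin{sit}\label{move}
We are given a marked cover $(f,A)$ and a simple branch point $t$, no
unramified preimage of which lies in $A$. We take for $w$ an affine
coordinate on $\PP^1$ such that $t$ is the only point of $B$ with
$|w|\leq 1$. Then $f^{-1}(\Delta)$ consists of a disc $z^2=w$ and of $d-2$
unramified discs. For $\tau\in D$, we replace the first disc by
$$\Delta_\tau=\{(w,z_\tau):z_\tau^2=w-\tau,\ |w|<1\},$$
glued over $\Delta\cap U$ by $z_\tau=(1-\tau/w)^{1/2}z$. The point
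$z_\tau=0$ is marked if $z=0$ was, and the other marked points are kept.
This gives marked covers $(f_\tau:X_\tau\to\PP^1,A_\tau)$ which all agree
over $U$, and in which $t$ has moved to $w=\tau$.
\end{sit}

\section{Reduction to a vanishing statement}

In this section we deduce Theorem \ref{main} and Theorem \ref{second}(i)
from a statement about vector bundles. It holds over a base curve of any
genus.

\begin{sit}\label{conn}
We are given a smooth connected projective curve $Y$, a vector bundle $E$ of
rank $n\geq 1$ on $Y$, a finite set $S\subset Y$, and a holomorphic
connection $\nabla$ on $E|_{Y\smallsetminus S}$ with irreducible monodromy.
We are also given $t\in S$, a disc $\Delta$ about $t$ containing no other
point of $S$, and a frame $e_1,\dots,e_n$ of $E|_\Delta$ such that
$$\nabla e_1=\alpha\,e_1\frac{dw}{w},\qquad
\nabla e_2=\dots=\nabla e_n=0,\qquad \alpha\in\CC\smallsetminus\ZZ.$$
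For $\tau\in D$, we let $E_\tau$ be the extension of $E|_U$ to $Y$ which has
over $\Delta$ the frame
$$e_1^\tau=(1-\tau/w)^\alpha e_1,\quad e_2,\ \dots,\ e_n.$$
\end{sit}

We have $\nabla e_1^\tau=\alpha\,e_1^\tau\,dw/(w-\tau)$, so this is the
isomonodromic deformation which moves the pole $t$. Nothing is assumed about
$\nabla$ at the other points of $S$.

\begin{thm}\label{vanish}
In Situation \ref{conn}, for all $\tau$ outside a discrete subset of $D$ we
have $H^0(Y,E_\tau)=0$ or $H^1(Y,E_\tau)=0$.
\end{thm}

The proof is given in the next section. To apply the theorem, we let
$N(f,A)$ be the cokernel of \eqref{lift}.

\begin{prop}\label{normal}
The sheaf $N=N(f,A)$ is locally free of rank $d-1$. If $2g-2+m>0$, then the
kernel and cokernel of $d\pi$ at $(f,A)$ are $H^0(\PP^1,N)$ and
$H^1(\PP^1,N)$.
\end{prop}

\begin{proof}
Local freeness is clear away from $B$. Let $y$ be a coordinate at $b\in B$.
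We must see that the generator $y\partial_y$ of $T_{\PP^1}(-B)$ is not
divisible by $y$ in $f_*(T_X(-A))$. Some point over $b$ is ramified or
marked. The lift of $\partial_y$ has a pole at a ramified point, and does
not vanish at an unramified one. It is therefore not a section of
$T_X(-A)$ near $f^{-1}(b)$, as required.

The second assertion follows from the long exact sequence of \eqref{lift},
since $H^0(X,T_X(-A))=0$.
\end{proof}

\begin{prop}\label{local}
In Situation \ref{move}, suppose that $f$ is indecomposable. Then each of
the two families of bundles
$$N(f_\tau,A_\tau)\qquad\text{and}\qquad
f_{\tau*}\cO_{X_\tau}/\cO_{\PP^1}$$
is a family $E_\tau$ as in Situation \ref{conn}.
\end{prop}

\begin{proof}
Let $S=B\cup\{\infty\}$. Write a vector field on $X_\tau$ as
$u\,\partial_w$, where $u$ is a meromorphic function. Over
$\PP^1\smallsetminus S$, this identifies both bundles at $\tau=0$ with the
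bundle of functions on $X$ modulo functions on $\PP^1$. The exterior
derivative gives this bundle a connection. Its monodromy is the
representation $\CC^d/\CC$ of $S_d$, which is irreducible. Both families are
independent of $\tau$ over $U$, so it remains to find frames over $\Delta$.

A function on $f_\tau^{-1}(\Delta)$ is a tuple $(u_1,u_2,\dots,u_{d-1})$,
where $u_1$ is a function on $\Delta_\tau$ and the others are functions on
the unramified discs. For $2\leq j\leq d-1$, let $e_j$ be the tuple with $1$
in position $j$ and $0$ elsewhere. Then $f_{\tau*}\cO_{X_\tau}$ has the
frame
$$(1,1,\dots,1),\quad (z_\tau,0,\dots,0),\quad e_2,\ \dots,\ e_{d-1},$$
and the first member generates $\cO_{\PP^1}$. Since
$z_\tau=(1-\tau/w)^{1/2}z$ and $dz=\frac12 z\,dw/w$, the remaining members
give the required frame of the quotient, with $\alpha=1/2$.

For vector fields, note that $\partial/\partial z_\tau=2z_\tau\partial_w$.
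The condition on $u_1$ is thus that it be divisible by $z_\tau$ if the
ramification point is unmarked, and by $z_\tau^2$ if it is marked. Put
$\alpha=1/2$ in the first case and $\alpha=3/2$ in the second. In both cases
the allowed $u_1$ form the free $\cO_\Delta$-module on $z_\tau^2=w-\tau$ and
$z_\tau^{2\alpha}$. The other $u_j$ are arbitrary holomorphic functions,
because the unramified discs contain no marked point. We obtain the frame
$$(w-\tau)(1,1,\dots,1),\quad (z_\tau^{2\alpha},0,\dots,0),\quad
e_2,\ \dots,\ e_{d-1}$$
of $f_{\tau*}(T_{X_\tau}(-A_\tau))$. Its first member generates the image of
\eqref{lift}, and again the remaining members give the required frame of the
quotient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{local} and Theorem \ref{vanish}, there is a $\tau$ for
which $N(f_\tau,A_\tau)$ has $H^0=0$ or $H^1=0$. By Proposition
\ref{normal}, $d\pi$ is injective or surjective at the point
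$(f_\tau,A_\tau)$ of $\cH(f,A)$. Its rank there is therefore
$\min\{r-3,3g-3+m\}$, the largest possible value. Since $\cH(f,A)$ is smooth
and irreducible, this is the generic rank, and hence the dimension of the
image.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zariski}]
Dominance implies $r\geq 3g$ by a dimension count. The converse is Theorem
\ref{main} with $A$ empty, provided there is a simple branch point. If there
is none, then the Riemann--Hurwitz formula gives $2r\leq 2g+2d-2$. Together
with $r\geq 3g$ this forces $d>2g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(i)]
Let $E_\tau=f_{\tau*}\cO_{X_\tau}/\cO_{\PP^1}$. For every $k\in\ZZ$, the
family $E_\tau(k\cdot\infty)$ is again as in Situation \ref{conn}. Countably
many discrete sets do not cover $D$, so for some $\tau$ every twist of
$E_\tau$ has $H^0=0$ or $H^1=0$. If $E_\tau$ had summands $\cO(n_1)$ and
$\cO(n_2)$ with $n_1\geq n_2+2$, both groups would be nonzero for $k=-n_1$.
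Thus $E_\tau$ is balanced, and balancedness is a Zariski open condition.
\end{proof}

\section{The case of one moving pole}

We now prove Theorem \ref{vanish}. The hypothesis $\alpha\notin\ZZ$ enters
through the following lemma, which we will use again in \S 5.

\begin{lem}\label{integral}
Let $\alpha\in\CC\smallsetminus\ZZ$, let $D_0\subset D$ be an open disc, and
let $a,b$ be holomorphic functions on $D_0\times\Delta$. Suppose that
\begin{equation}\label{bilinear}
\oint\frac{(1-\tau/w)^\alpha}{(1-\sigma/w)^\alpha}\,
a(\tau,w)\,b(\sigma,w)\,dw=0\qquad\text{for all }\sigma,\tau\in D_0.
\end{equation}
Then $a$ or $b$ is identically zero.
\end{lem}

\begin{proof}
Suppose not, and write
$$a(\tau,w)=(w-\tau)^k\tilde a(\tau,w),\qquad
b(\sigma,w)=(w-\sigma)^\ell\tilde b(\sigma,w),$$
with $k,\ell\geq 0$ as large as possible. Neither $\tilde a(\sigma,\sigma)$
nor $\tilde b(\sigma,\sigma)$ vanishes identically, so we may fix
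$\sigma\in D_0$ at which both are nonzero.

Put $\tau=\sigma+\delta$ with $\delta$ small, and $p=k+\ell+1$. On the
circle of integration we have $|w-\sigma|>1/4$, and the quotient in
\eqref{bilinear} equals $(1-\delta/(w-\sigma))^\alpha$. The integrand is
therefore
\begin{multline*}
\Bigl(1-\frac{\delta}{w-\sigma}\Bigr)^{\alpha+k}(w-\sigma)^{p-1}\,
\tilde a(\tau,w)\,\tilde b(\sigma,w)\\
=\sum_{j\geq 0}\binom{\alpha+k}{j}(-\delta)^j(w-\sigma)^{p-1-j}\,
\tilde a(\tau,w)\,\tilde b(\sigma,w),
\end{multline*}
and the series converges uniformly. The terms with $j<p$ are holomorphic on
$\Delta$, so they integrate to zero. The sum of the terms with $j>p$ is
$O(\delta^{p+1})$. By Cauchy's formula for the term $j=p$, the integral is
$$2\pi i\binom{\alpha+k}{p}\,\tilde a(\sigma,\sigma)\,
\tilde b(\sigma,\sigma)\,(-\delta)^p+O(\delta^{p+1}).$$
The binomial coefficient is nonzero because $\alpha\notin\ZZ$. This
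contradicts \eqref{bilinear} for small $\delta\neq 0$.
\end{proof}

Irreducibility enters through the next lemma.

\begin{lem}\label{first}
In Situation \ref{conn}, let $s$ be a nonzero holomorphic section of $E$
over $U$. Then the coefficient of $e_1$ in $s|_{\Delta\cap U}$ is not
identically zero. The same holds for a nonzero section of
$E^\vee\otimes K_Y$ over $U$, with respect to the dual frame
$\epsilon_1,\dots,\epsilon_n$.
\end{lem}

\begin{proof}
If the coefficient vanishes, then $s$ is annihilated by a local branch of
$w^\alpha\epsilon_1$, which is a nonzero flat section of $E^\vee$. As $s$ is
single-valued, it is then annihilated by every analytic continuation of this
flat section in $U\smallsetminus S$. The inclusion of $U\smallsetminus S$ in
$Y\smallsetminus S$ is a homotopy equivalence, and the monodromy of $E^\vee$
is irreducible. Hence these continuations span the fibers of $E^\vee$, and
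$s=0$. For the second assertion, argue in the same way with the flat section
$w^{-\alpha}e_1$ of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
The $E_\tau$ form a holomorphic vector bundle on $Y\times D$. By Serre
duality, $H^1(Y,E_\tau)$ is dual to $H^0(Y,E_\tau^\vee\otimes K_Y)$. By
Grauert's theorems, the functions $h^0(E_\tau)$ and
$h^0(E_\tau^\vee\otimes K_Y)$ are constant outside a closed discrete subset
of $D$, and outside this subset every section extends locally to a
holomorphic family of sections. We must show that one of the two constants
is zero.

Suppose both are positive. Over a small disc $D_0$ we can then choose
holomorphic families of nonzero sections $s_\tau$ of $E_\tau$ and
$\varphi_\sigma$ of $E_\sigma^\vee\otimes K_Y$. By the definition of
$E_\tau$, over $\Delta\cap U$ they have the form
\begin{align*}
s_\tau&=(1-\tau/w)^{\alpha}a_1(\tau,w)\,e_1
+\sum_{j\geq 2}a_j(\tau,w)\,e_j,\\
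\varphi_\sigma&=\Bigl((1-\sigma/w)^{-\alpha}b_1(\sigma,w)\,\epsilon_1
+\sum_{j\geq 2}b_j(\sigma,w)\,\epsilon_j\Bigr)dw,
\end{align*}
where all the $a_j$ and $b_j$ are holomorphic on $D_0\times\Delta$.

The bundles $E_\tau$ and $E_\sigma$ coincide over $U$. So even for
$\sigma\neq\tau$, the contraction $\langle s_\tau,\varphi_\sigma\rangle$ is
a holomorphic $1$-form on $U$. The circle $|w|=3/4$ bounds a compact
subsurface of $U$, and Stokes' theorem gives
$$\oint\langle s_\tau,\varphi_\sigma\rangle=0.$$
For $j\geq 2$ the form $a_jb_j\,dw$ is holomorphic on $\Delta$ and
contributes nothing. What remains is \eqref{bilinear} for $a_1$ and $b_1$.
By Lemma \ref{integral} one of these is identically zero, which contradicts
Lemma \ref{first}.
\end{proof}

This completes the proofs of Theorem \ref{main}, Corollary \ref{zariski} and
Theorem \ref{second}(i).

\section{Monodromy}

In this section we prove Theorem \ref{second}(ii). The family in question is
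a smooth projective family over a connected finite \'etale cover $T$ of
$\PP^1\smallsetminus(B\smallsetminus\{t\})$. Near any point of $T$ it is
described by Situation \ref{move}, with $A$ empty. We set $V=H^1(X,\CC)$,
and identify $V$ with the cohomology of nearby fibers.

\begin{lem}\label{noflat}
No nonzero class in $V$ is represented by a holomorphic form $\omega_\tau$
on $X_\tau$ for all $\tau$ in an open disc $D_0\subset D$.
\end{lem}

\begin{proof}
Suppose that the $\omega_\tau$ represent a fixed class. They depend
holomorphically on $\tau$, since the Hodge bundle is a holomorphic subbundle
of $V\otimes\cO$. Let $I_\tau$ be the primitive of $\omega_\tau$ on
$\Delta_\tau$ which vanishes at $z_\tau=0$. Separating even and odd parts,
we write
$$I_\tau=a_0(\tau,w)+z_\tau\,a(\tau,w),\qquad
\omega_\tau=\bigl(b_0(\tau,w)+z_\tau^{-1}\,b(\tau,w)\bigr)dw,$$
with $a_0,a,b_0,b$ holomorphic on $D_0\times\Delta$.

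On $f^{-1}(U)$ the forms $\omega_\tau$ and $\omega_\sigma$ have the same
periods, so $\omega_\tau-\omega_\sigma=dF$ for a holomorphic function $F$.
By Stokes' theorem, the integral of $F\omega_\sigma$ over the preimage of
the circle $|w|=3/4$ is zero. The unramified discs contribute nothing,
because $F\omega_\sigma$ extends holomorphically across them. On the
remaining circle, $F$ differs from $I_\tau-I_\sigma$ by a constant, and both
$\omega_\sigma$ and $I_\sigma\omega_\sigma$ extend across $\Delta_\sigma$.
Hence $I_\tau\omega_\sigma$ has integral zero over this circle. Summing over
its two sheets, we find
$$\oint\frac{z_\tau}{z_\sigma}\,a(\tau,w)\,b(\sigma,w)\,dw=0.$$
This is \eqref{bilinear} with $\alpha=1/2$, so $a=0$ or $b=0$. Since
$\omega_\tau=dI_\tau$, we have $b=0$ in either case.

The meromorphic function $u=\omega_\tau/dw$ thus takes the same values on
two sheets of $f_\tau$, so $\CC(w,u)$ is a proper subfield of $\CC(X_\tau)$.
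By indecomposability, $u\in\CC(w)$. It follows that $\omega_\tau$ is $1/d$
times the pullback of its trace. The trace is a holomorphic form on $\PP^1$,
so $\omega_\tau=0$.
\end{proof}

Replacing $T$ by a finite \'etale cover, we may assume that the Zariski
closure $G\subset\Sp(V)$ of the monodromy is connected. Let $\fg$ be its Lie
algebra. We use three facts about polarized variations of Hodge structure on
a smooth quasi-projective base.
\begin{itemize}
\item[(a)] The group $G$ is semisimple \cite[4.2.9]{de1}.
\item[(b)] The variation $V$ is a direct sum of complex variations of Hodge
structure whose local systems are irreducible \cite[Prop.\ 1.13]{de3}.
\item[(c)] Outside a countable subset of $T$, the group $G$ is a normal
subgroup of the Mumford--Tate group of the fiber \cite[Thm.\ 1]{an}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{second}(ii)]
Let $\theta:H^{1,0}\to H^{0,1}$ be the derivative of the period map with
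respect to $\tau$. Differentiating the gluing in Situation \ref{move} shows
that the Kodaira--Spencer class is represented, up to sign, by
$(2z_\tau)^{-1}\partial/\partial z_\tau$. The bilinear form on $H^{1,0}$
corresponding to $\theta$ is therefore a nonzero multiple of the product of
the values of two forms at $z_\tau=0$. The canonical series has no base
points, so $\theta$ has rank exactly one everywhere.

We claim that $G$ acts irreducibly on $V$. Otherwise the decomposition in
(b) has at least two summands. Since $\theta$ respects the decomposition and
has rank one, it vanishes on some summand $V'$ over an open disc. There the
$(1,0)$ part of $V'$ is flat, so it is zero by Lemma \ref{noflat}. But then
the complex conjugate of $V'$ is flat and of type $(1,0)$, which again
contradicts the lemma. This proves the claim.

Next we show that $\theta\in\fg$, where $\theta$ is extended by zero on
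$H^{0,1}$. Let $h_\tau$ be the endomorphism of $V$ which is $1$ on
$H^{1,0}(X_\tau)$ and $-1$ on $H^{0,1}(X_\tau)$. By (c) and continuity,
$[h_\tau,\fg]\subset\fg$ for all $\tau$. By (a) every derivation of $\fg$ is
inner, so Schur's lemma shows that $h_\tau$ differs from an element of $\fg$
by a scalar. Both have trace zero, so $h_\tau\in\fg$. It follows that $\fg$
contains $\partial h_\tau/\partial\tau$, and also its component in
$\Hom(H^{1,0},H^{0,1})$, since this is an eigenspace of
$\operatorname{ad}h_\tau$. Differentiating $h_\tau\omega_\tau=\omega_\tau$
for a family of holomorphic forms shows that this component is $2\theta$.

We finish with a variant of the argument of Kazhdan and Margulis
\cite[5.11]{de2}. For $v\in V$ let $n_v=\langle\,\cdot\,,v\rangle v$, using
the symplectic form, and let $\Gamma=\{v:n_v\in\fg\}$. This is a closed
$G$-stable cone. It is nonzero, because every element of rank one in
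$\mathfrak{sp}(V)$ is of the form $n_v$. If $v,v'\in\Gamma$ and
$\langle v,v'\rangle\neq 0$, then $[n_v,n_{v'}]$ is a nonzero multiple of
$n_{v+v'}-n_v-n_{v'}$, so $\Gamma$ contains the span of $v$ and $v'$.

Let $L\neq 0$ be a maximal linear subspace of $\Gamma$. If $v\in\Gamma$ is
not orthogonal to $L$, then $\Gamma$ contains a dense subset of $L+\CC v$,
and hence all of it, so $v\in L$. Thus $\Gamma\subset L\cup L^\perp$. The
$G$-orbit of a nonzero vector of $\Gamma$ is an irreducible variety, so it
lies in $L$ or in $L^\perp$. It also spans $V$, and therefore $L=V$. The
$n_v$ span $\mathfrak{sp}(V)$, so $G=\Sp(V)$.

By (c), the Mumford--Tate group of a very general fiber contains $\Sp(V)$.
The endomorphisms of its Jacobian are therefore scalars.
\end{proof}

\section{Hurwitz spaces with many components}

We now prove Theorem \ref{many}. The construction uses a family of cyclic
covers for which one eigenspace in cohomology consists entirely of
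holomorphic forms. Such families are classical; see \cite{mc}. The relation
between Eisenstein lattices and covers of the $(2,3,6)$ orbifold appears, for
an indefinite lattice, in Thurston's work on triangulations \cite{th}.

Let $\zeta=e^{\pi i/3}$, $R=\ZZ[\zeta]$ and $J=\CC/R$. The quotient map
$\psi:J\to J/\langle\zeta\rangle=\PP^1$ has three branch points
$b_2,b_3,b_6$, and every point over $b_n$ has ramification index $n$. The
only point over $b_6$ is $0$, which is the only fixed point of $\zeta$.

Fix distinct $x_4,x_5,x_6\in\CC$, and let $\mathbf{x}=(x_1,x_2,x_3)$ range
over a small ball $\Omega\subset\CC^3$ on which all six $x_i$ are distinct.
Let $C=C_{\mathbf{x}}$ be the smooth plane sextic
$$y^6=(x-x_1)\cdots(x-x_6),$$
with the automorphism $\rho(x,y)=(x,\zeta y)$. A basis for its holomorphic
forms is given by $x^iy^j\,dx/y^5$ with $i+j\leq 3$. On these, $\rho^*$ has
the eigenvalue $\zeta$ four times, and does not have the eigenvalue
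$\bar\zeta$. Hence the $\zeta$-eigenspace in $H^1(C,\CC)$ has dimension $4$,
and consists of classes of holomorphic forms. It contains
$$\Lambda=\{v\in\Hom(H_1(C,\ZZ),R):v\circ\rho_*=\zeta v\}$$
as a lattice, which is a free $R$-module of rank $4$. We identify the
lattices for different $\mathbf{x}\in\Omega$ by parallel transport.

For nonzero $v\in\Lambda$, integrating the corresponding holomorphic form
from the point $(x_1,0)$ gives a map $F:C\to J$. It induces $v$ on $H_1$,
and satisfies $F\circ\rho=\zeta F$. Its degree $q(v)$ is a positive definite
quadratic form in $v$, which is determined by the cup product and so is
independent of $\mathbf{x}$. Passing to quotients, we obtain a map
$$f_{v,\mathbf{x}}:\PP^1=C/\langle\rho\rangle\longrightarrow
J/\langle\zeta\rangle=\PP^1$$
of degree $d=q(v)$, which depends holomorphically on $\mathbf{x}$.

\begin{lem}\label{type}
For each $v\neq 0$ there is an $\mathbf{x}\in\Omega$ such that
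$f_{v,\mathbf{x}}$ has types $(2^{d/2})$, $(3^{d/3})$ and $(6^{d/6-1},1^6)$
over $b_2,b_3,b_6$, and has exactly three other branch points, all simple.
The unramified points over $b_6$ are the $x_i$.
\end{lem}

\begin{proof}
Write $f=f_{v,\mathbf{x}}$. The map $C\to\PP^1$ is unramified away from the
$x_i$. So at any point of $f^{-1}(b_n)$ other than the $x_i$, the
ramification index of $f$ is divisible by $n$. The points $(x_i,0)$ are
fixed by $\rho$, so they map to $0\in J$. Near each of them we have
$F(\zeta y)=\zeta F(y)$. It follows that $f(x_i)=b_6$, and that the index of
$f$ at $x_i$ is congruent to $1$ modulo $6$.

The three special fibers therefore contain at most
$$\frac d2+\frac d3+\Bigl(\frac{d-6}{6}+6\Bigr)=d+5$$
points, and account for at least $2d-5$ of the total ramification $2d-2$.
There are thus at most three other branch points. If there are exactly
three, then they are simple and the special fibers have the stated types.

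Consider the holomorphic map $\Omega\to\Sym^{2d-2}\PP^1$ which sends
$\mathbf{x}$ to the branch divisor of $f$. There are finitely many covers of
degree $d$ with a given branch divisor. Each of them determines the set of
the $x_i$ up to automorphism of $\PP^1$, as the set of points over $b_6$
whose index is not divisible by $6$. So our map has finite fibers, and its
image is not contained in a variety of dimension $2$. In particular, for
some $\mathbf{x}$ there are more than two branch points besides the $b_n$.
\end{proof}

\begin{lem}\label{indec}
If $v:H_1(C,\ZZ)\to R$ is surjective, then the cover in Lemma \ref{type} has
monodromy group $S_d$.
\end{lem}

\begin{proof}
It suffices to show that $f$ is indecomposable. Suppose that
$f=f_2\circ f_1$, where $f_1:\PP^1\to Z$ has degree at least $2$. A branch
point of $f_2$ has at most $d-2$ preimages under $f$, so it is one of the
$b_n$. The indices of $f_2$ over $b_n$ divide indices of $f$, and hence
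divide $n$. Moreover, $f_2$ is unramified at $f_1(x_1)$.

Let $J'$ be the normalization of $Z\times_{\PP^1}J$. It is connected,
because $J'\to Z$ is totally ramified over $f_1(x_1)$. By Abhyankar's lemma,
$J'\to J$ is unramified of degree $\deg f_2$. Since $F$ factors through
$J'$, the image of $v$ lies in a subgroup of index $\deg f_2$ in $R$. Hence
$\deg f_2=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
Let $d>6$, and let $f$ be any cover of the type in the theorem, normalized
so that its special branch points are $b_2,b_3,b_6$. Let $C_f$ be the
normalization of the fiber product of $f$ and $\psi$. It comes with an
automorphism of order $6$ and an equivariant map to $J$. As $f$ moves in the
Hurwitz space, these data vary in a topologically locally trivial family.
For $f=f_{v,\mathbf{x}}$ they are $C$, $\rho$ and $F$. Consequently, if the
covers attached by Lemma \ref{type} to $v$ and $v'$ lie in the same
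component, then some automorphism of $\Lambda$ preserving $q$ takes $v$ to
$v'$. As $q$ is positive definite, the number $M$ of such automorphisms is
finite.

It remains to count vectors. The lattice $\Lambda$ has rank $8$ over $\ZZ$,
so the number of nonzero $v$ with $q(v)\leq Q$ is asymptotic to $\kappa Q^4$
for some $\kappa>0$. The image of $v$ is an ideal of the principal ideal
domain $R$. Thus $v$ is surjective if and only if it is not divisible in
$\Lambda$ by a prime of $R$. By M\"obius inversion, such vectors have
density $\prod_{\mathfrak p}(1-\#(R/\mathfrak p)^{-4})>0$.

Let $n_d$ be the number of components in degree $d$ with monodromy $S_d$.
Each accounts for at most $M$ surjective vectors. By Lemmas \ref{type} and
\ref{indec}, there is a $c>0$ such that $\sum_{d\leq Q}n_d\geq cQ^4$ for all
large $Q$. This is impossible if $n_d<cd^3$ for all but finitely many $d$.
\end{proof}

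\section{Loose ends}

We first return to pure-cycle covers, that is, to covers with only one
ramified point over each branch point.

\begin{cor}\label{lo}
Let $g\geq 0$, and let $2\leq e_1,\dots,e_m\leq d$ satisfy
$\sum_i(e_i-1)=2d-2-g$. Consider the space of maps $X\to\PP^1$ of degree $d$
from curves of genus $g$, ramified to order $e_i$ at distinct points $P_i$
and simply ramified at $3g$ further points. Then every component of this
space dominates $\cM_{g,m}$ by way of $(X,P_1,\dots,P_m)$.
\end{cor}

\begin{proof}
The case $g=0$ is \cite[Prop.\ 3.2]{l-o}, so let $g\geq 1$. If $g=1$, then
$\sum_i(e_i-1)$ is odd and $m\geq 1$. Hence $2g-2+m>0$ in all cases. The
images of the ramification points can be moved independently, so a general
member $f$ of any component is a pure-cycle cover with $m+3g$ branch points.
By Theorem \ref{main}, it is enough to show that $f$ is indecomposable.

Suppose that $f=f_2\circ f_1$, with $k=\deg f_1\geq 2$ and $\deg f_2\geq 2$.
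The map $f_2$ has at least two ramification points. Every point of $X$ above
one of them is ramified for $f$, so $f_1$ is totally ramified over each, and
the index of $f$ there is at least $4$. The $3g$ simple ramification points
of $f$ are therefore additional ramification points of $f_1$. The
Riemann--Hurwitz formula for $f_1$ gives
$$2g-2\geq -2k+2(k-1)+3g,$$
which is false for $g\geq 1$.
\end{proof}

This is a positive answer to \cite[Question 5.4]{l-o}. It makes the
irreducibility theorem \cite[Thm.\ 5.5]{l-o}, for pure-cycle Hurwitz spaces
with $3g$ simple branch points, unconditional.

Theorem \ref{vanish} also has a consequence for the Riemann--Hilbert
problem. Suppose that $Y=\PP^1$, that $\nabla$ is logarithmic, and that
$\deg E=0$. The proof of Theorem \ref{second}(i) shows that $E_\tau$ is
trivial for general $\tau$. Thus the given monodromy and exponents are
realized by a Fuchsian system after an arbitrarily small motion of the
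single pole $t$.

\begin{rem}\label{spin}
Theorem \ref{vanish} fails for residues of rank two. Let $f$ be a cover of
degree $d\geq 5$ and positive genus whose branch cycles are all $3$-cycles,
and let $P$ be the sum of its ramification points. Then
$\vartheta=f^*\cO(-1)\otimes\cO(P)$ is a theta characteristic. The bundle
$E=f_*\vartheta/\cO(-1)$ has the same cohomology as $\vartheta$. It carries
a connection whose monodromy is the irreducible representation $\CC^d/\CC$
of $A_d$, and whose residue at each branch point has rank two, with nonzero
eigenvalues $\pm 1/3$. By work of Fried and Serre \cite{fr,se}, there is a
component of the Hurwitz space on which $h^0(\vartheta)$ is always odd. On
that component, neither $H^0(E)$ nor $H^1(E)$ ever vanishes.
\end{rem}

This example does not concern the bundle $N(f,A)$, so it leaves open the
remaining case of Zariski's question for indecomposable covers.

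\begin{ques}
Let $f$ be an indecomposable cover of genus $g\geq 2$ with at least $3g$
branch points, none of them simple. Must $\cH(f)$ dominate $\cM_g$?
\end{ques}

Finally, Theorem \ref{many} shows that three simple branch points do not
suffice for the ramification type to determine a component with monodromy
$S_d$. We know of no such example with more than three.

\begin{ques}
Is a Hurwitz space of covers with monodromy $S_d$ irreducible whenever it is
nonempty and has at least four simple branch points?
\end{ques}

\end{document}
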